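\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}

\begin{document}
\title{Equidistribution of overconvergent eigenforms \\ (Kummer congruences and a $p$-adic vertical Sato--Tate law)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
List the finite slope overconvergent cusp eigenforms of a fixed even weight and tame level $\Gamma_0(N)$ in order of slope. For $p \geq 5$, we prove that their Hecke eigenvalues away from $Np$ have a limiting distribution modulo every power of $p$. We also prove Kummer-type congruences between eigenforms whose positions in the list are $p$-adically close. The same limit measures govern the classical eigenforms of level $N$ as the weight grows, which answers a question of Buzzard and Gee in that setting. No condition is placed on the residual Galois representations. The main step is to show that most eigenforms lie in families whose degree and modulus of continuity do not depend on the slope.
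\end{abstract}

\tableofcontents

\section{Introduction}

Let $p \geq 5$ be a prime and $N$ a positive integer prime to $p$. Fix an embedding $\overline\Q \subset \overline\Q_p$, let $v$ be the valuation with $v(p) = 1$, and let $\cO$ be the ring of integers of $\overline\Q_p$. Set $\T := \Z[T_\ell : \ell \nmid Np]$. An \emph{eigensystem} is a ring homomorphism $\T \to \cO$. For $\nu \geq 1$, its reduction modulo $p^\nu$ is a point of the discrete set
\[
\cE_\nu := \mathrm{Hom}(\T, \cO/p^\nu\cO).
\]
We write $\delta_\nu(\phi)$ for the point mass at the reduction of $\phi$, and $\|\mu\| := \sup_{S \subset \cE_\nu} |\mu(S)|$.

Let $k$ be an even integer, of either sign. The operator $U = U_p$ acts on the space $S^\dagger_{k+2}$ of overconvergent cusp forms of weight $k+2$ and tame level $\Gamma_0(N)$. The valuations of its nonzero eigenvalues are the \emph{slopes}. Denote by
\[
f_{k,1},\ f_{k,2},\ f_{k,3},\ \ldots
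\]
the eigensystems in the finite slope part of $S^\dagger_{k+2}$, counted with algebraic multiplicity and listed by non-decreasing slope. Ties may be ordered in any way. Calegari \cite{Cal} has developed an analogy between this sequence and the sequence of Maass forms, in which the slope stands for the Laplace eigenvalue. It leads one to ask how $f_{k,n}$ behaves as $n \to \infty$. Our first main result is that it equidistributes.

\begin{theorem}\label{T: fixed weight}
There is a constant $c = c(p,N) > 0$ with the following property. For every even $k$ and every $\nu \geq 1$, there is a countably supported probability measure $\mu_{k,\nu}$ on $\cE_\nu$ such that
\[
\Big\| \frac1n \sum_{j=1}^n \delta_\nu(f_{k,j}) - \mu_{k,\nu} \Big\| \ll_{k,\nu} n^{-c/\nu}.
\]
\end{theorem}

The sequence is far from random. Up to a bounded displacement, it is nearly periodic modulo each power of $p$:

\begin{theorem}\label{T: Kummer}
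For every $\varepsilon > 0$ there is an integer $K = K(\varepsilon,p,N)$ with the following property. Let $k$ be even, let $\nu \geq 1$, and let $\Pi$ be a positive multiple of
\[
[SL_2(\Z) : \Gamma_0(N)] \cdot \frac{p^2-1}{12} \cdot p^{K\nu}.
\]
Then for every $n$ outside a set of upper density at most $\varepsilon$, there is an $n'$ such that
\[
|n' - (n + \Pi)| \leq K \qquad \text{and} \qquad f_{k,n'} \equiv f_{k,n} \pmod{p^\nu}.
\]
\end{theorem}

There is a parallel question for classical forms. Serre \cite{Se} and Conrey, Duke and Farmer \cite{CDF} found the limiting distribution in $\mathbb R$ of the normalized eigenvalues of $T_\ell$ as the weight grows. Buzzard and Gee \cite[Section 1.1]{BG} ask whether the associated $p$-adic Galois representations equidistribute in their deformation space when the weight is allowed to vary. They also ask \cite[Section 2.2]{BG} how the eigenvalues of $T_\ell$ behave in $\overline\Q_p$ for $\ell \neq p$. For fixed level and growing weight, the answer is given by the measures of Theorem \ref{T: fixed weight}.

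\begin{theorem}\label{T: weight aspect}
For large even $k$, with $f$ running over a basis of $\T$-eigenforms of $S_{k+2}(\Gamma_0(N))$,
\[
\Big\| \frac{1}{\dim S_{k+2}(\Gamma_0(N))} \sum_f \delta_\nu(f) - \mu_{k,\nu} \Big\| \ll_\nu k^{-c/\nu}.
\]
Furthermore, $\|\mu_{k,\nu} - \mu_{k',\nu}\| \ll p^{-c\,v(k-k')/\nu}$ whenever $k \equiv k' \pmod{p-1}$.
\end{theorem}

Suppose then that $k \to \infty$ within one class modulo $p-1$, and that $k$ converges in $\Z_p$. The eigensystems of weight $k+2$ have a limiting distribution modulo every $p^\nu$. In particular the valuations $v(a_\ell(f))$ have a limiting distribution on $[0,\infty]$. Some condition on $k$ is unavoidable, since the traces of a Galois representation determine its determinant.

Modulo the maximal ideal of $\cO$ there are only finitely many eigensystems, and their multiplicities were studied by Jochnowitz \cite{Jo}. Modulo $p^\nu$, the traces of Hecke operators are periodic in the weight by work of Bergstr\"om and de Vries \cite{BdV}. Such congruences do not locate individual eigenvalues once the dimension is large. Coleman's families \cite{Co2} do locate them, but on discs which depend on the slope $h$. Wan's bound \cite{Wa} for the constancy of slope multiplicities, for example, asks for weights congruent modulo $p^{O(h^2)}$. Liu, Truong, Xiao and Zhao \cite{LTXZ} determined the slopes, and proved Gouv\^ea's law for their distribution, when $p \geq 11$ and the residual representation is reducible and sufficiently generic at $p$. Bao, Bergdall and Levin \cite{BBL} count the modular points on each component of a crystalline deformation space of given weight. The theorems above concern the eigensystems themselves. They include the Eisenstein and supersingular residual representations, and so apply in level one.

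The proof uses the cohomology of infinite symmetric powers, which interpolates that of $Sym^k$ by a $p$-adic variable $\kappa$. At $\kappa = i-1$, the Fredholm determinant of $U$ has a polynomial factor coming from $Sym^{i-1}$, and this forces a vertex in its Newton polygon. We show that for suitable $i$ the vertex survives on a disc about $i-1$ whose radius does not depend on $i$, once some very small holes are removed. Consecutive vertices enclose families of bounded degree. Thus, for most $n$, the $n$-th eigensystem is continuous in $\kappa$, uniformly in $n$ (Theorem \ref{T: matching}). The Atkin--Lehner operator reverses the order of the classical eigenforms, and so turns continuity in $\kappa$ into continuity in $n$.

Several ingredients come from earlier work. Lemma \ref{L: Gauss} is a form of the halo estimate of Liu, Wan and Xiao \cite{LWX}. The idea of combining it with corank bounds for general minors is due to \cite{LTXZ}, and our polynomial $g_i$ is modelled on the ghost series of Bergdall and Pollack \cite{BP2}. Atkin--Lehner symmetry was used in \cite{BP1, LWX} to produce arithmetic progressions of slopes near the boundary of weight space. Unlike \cite{LTXZ}, we do not compute the Newton polygon, and this is why no genericity is needed.

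The hypothesis $p \geq 5$ is essential in our proofs of Theorem \ref{T: estimate} and Lemma \ref{L: good levels}. We do not treat $p = 2, 3$, and we have no closed formula for $\mu_{k,\nu}$.

Implied constants depend only on $p$, $N$, and any subscripts shown. The letter $c$ denotes a positive constant depending only on $p$ and $N$, which may decrease from line to line. We enlarge finite coefficient fields without comment.

\section{Infinite symmetric power cohomology}\label{S: cohomology}

Fix an even class $\beta \in \Z/(p-1)\Z$. Let $\omega$ be the Teichm\"uller character and $\langle x \rangle := x/\omega(x)$. For $\kappa \in \cO$ set $\chi(x) := \omega(x)^\beta \langle x \rangle^\kappa$. Let $\Sigma$ be the monoid of nonsingular matrices $\gamma = \left(\begin{smallmatrix} \gamma_1 & \gamma_2 \\ \gamma_3 & \gamma_4 \end{smallmatrix}\right)$ over $\Z_p$ with $p \mid \gamma_3$ and $p \nmid \gamma_4$. Define $A_\kappa$ to be the Tate algebra $\Q_p(\kappa)\langle z \rangle$ with the right action
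\[
(f|\gamma)(z) := \chi(\gamma_3 z + \gamma_4)\, f\Big( \frac{\gamma_1 z + \gamma_2}{\gamma_3 z + \gamma_4} \Big).
\]
The action preserves the unit ball. In the terminology of \cite{Ha}, $A_\kappa$ is an infinite $\kappa$-symmetric power; its dual is the module of distributions used in \cite{PS}. For an affinoid subdomain $\cU$ of the closed unit disc, the same formula defines an action on $A_\cU := \cO(\cU)\langle z \rangle$. We write $A$ for any of these modules.

Set
\[
\Gamma := \Gamma_0(Np), \qquad d := [SL_2(\Z):\Gamma]/6, \qquad H_\kappa := H^1(\Gamma, A_\kappa).
\]
The double cosets of $\mathrm{diag}(p,1)$ and $\mathrm{diag}(\ell,1)$ give commuting operators $U$ and $T_\ell$ on $H_\kappa$. By Lemma \ref{L: cochains} below, $U$ comes from a completely continuous operator on cochains. Hence the parts of $H_\kappa$ of bounded slope are finite dimensional direct summands. The cohomology of the unit ball projects to a $\T$-stable lattice in each of them, so $\T$ has eigenvalues in $\cO$. Denote by
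\[
\Phi(\beta,\kappa) = \big(\phi_1(\beta,\kappa), \phi_2(\beta,\kappa), \ldots\big)
\]
the eigensystems in the finite slope part of $H_\kappa$, with multiplicity and by non-decreasing slope.

\subsection{Integer weights}

Let $k \geq 0$ be an integer and set $\psi := \omega^{\beta-k}$. The polynomials of degree at most $k$ form a submodule $V_k = Sym^k \otimes \psi$ of $A_k$. The Eichler--Shimura isomorphism gives
\[
H^1(\Gamma, V_k) \cong M_{k+2}(\Gamma,\psi) \oplus S_{k+2}(\Gamma,\psi)
\]
as Hecke modules. This space has dimension $d(k+1) + O(1)$. If the first column of $\gamma$ is divisible by $p$, then $\gamma$ sends the unit ball of $A_k$ to integral power series in $pz$, so it has norm at most $p^{-k-1}$ on $A_k/V_k$. Consequently $H_k$ and $H^1(\Gamma,V_k)$ have the same part of slope less than $k+1$.

The next lemma is standard. A proof is given in Section \ref{SS: comparison}.

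\begin{lemma}\label{L: comparison}
Let $k \in \Z$ and $k \equiv \beta \pmod{p-1}$. Apart from finitely many terms and the ordering of ties, $\Phi(\beta,k)$ is the sequence $f_{k,1}, f_{k,1}, f_{k,2}, f_{k,2}, \ldots$.
\end{lemma}

\begin{lemma}\label{L: reflection}
Let $k \geq 0$ and $k \not\equiv \beta \pmod{p-1}$, and set $\beta^* := 2k - \beta$. Take the first $d(k+1)$ terms of $\Phi(\beta,k)$, reverse their order, and twist them by $\psi^{-1}$. After deleting $O(1)$ terms on each side, the result is the list of the first $d(k+1)$ terms of $\Phi(\beta^*,k)$, with its ties suitably ordered.
\end{lemma}

\begin{proof}
Since $\psi \neq 1$, every form in $S_{k+2}(\Gamma,\psi)$ is new at $p$. By \cite{AL}, the Atkin--Lehner operator at $p$ is an isomorphism onto $S_{k+2}(\Gamma,\psi^{-1})$ which twists eigensystems by $\psi^{-1}$ and replaces the slope $h$ by $k+1-h$. The slope $0$ has bounded multiplicity by Hida theory \cite{Hi}, and hence so does the slope $k+1$. The Eisenstein series also span a space of bounded dimension. The remaining terms correspond as stated.
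\end{proof}

\subsection{The operator $U$ on cochains}

The group $\Gamma' := \Gamma_0(N) \cap \Gamma(3)$ is free, say of rank $r-1$, and surjects onto $SL_2(\F_p)$. Set $\Delta := \Gamma' \cap \Gamma$ and $t := (p+1)r$. Restriction and corestriction make $H^1(\Gamma,A)$ a $U$-stable direct summand of $H^1(\Delta,A)$, compatibly with specialization.

For each $a \in \mathbb P^1(\F_p)$ choose $\sigma_a \in \Gamma'$ such that $u_a := \sigma_a^{-1}\binom10$ spans the line $a$ modulo $p$. Let $w := \left(\begin{smallmatrix} 0 & 1 \\ -p & 0 \end{smallmatrix}\right)$. The matrix $\sigma_{a'}\sigma_a^{-1}w$ has first column divisible by $p$, and its lower right entry is $\det(u_{a'},u_a)$. It therefore lies in $\Sigma$ when $a' \neq a$. Define a completely continuous operator on $A^{p+1}$ by
\[
(B_0 f)_a := \sum_{a' \neq a} f_{a'} | \sigma_{a'}\sigma_a^{-1} w,
\]
and let $B := B_0^{\oplus r}$ act on $A^t$.

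\begin{lemma}\label{L: cochains}
The cohomology $H^\bullet(\Delta,A)$ is computed by a complex $C^0 \to C^1$ with $C := C^0 \oplus C^1 = A^t$. The operator $U$ is induced by the chain map $G \circ B$, where $G$ is given by an invertible $t \times t$ matrix over $\Z[\Gamma_0(p)]$ which does not depend on $\kappa$.
\end{lemma}

\begin{proof}
View $f \in A$ as the homogeneous function $\chi(x_2) f(x_1/x_2)$ on those $x \in \Z_p^2$ with $x_2$ a unit. Then $\mathcal A_a := A|\sigma_a$ consists of functions on the primitive vectors which do not reduce to the line $a$. Let $\mathcal B_a$ be the space of homogeneous functions $F$, on the primitive vectors which do reduce to $a$, such that $F|\sigma_a^{-1}w \in A$. The group $\Gamma'$ acts on $\mathcal A := \bigoplus \mathcal A_a$ and on $\mathcal B := \bigoplus \mathcal B_a$. In these terms $B_0$ is the equivariant map $\mathcal A \to \mathcal B$ sending $(F_a)_a$ to $(\sum_{a' \neq a} F_{a'})_a$.

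Let $\xi := \mathrm{diag}(p,1)$. The module $\mathcal A$ is induced from the $\Delta$-module $A$. The module $\mathcal B$ is induced from the stabilizer $\xi\Delta\xi^{-1}$ of the line through $\binom01$, and $F \mapsto F|\xi$ identifies the summand at that line with $A$. Shapiro's lemma thus identifies both $H^\bullet(\Gamma',\mathcal A)$ and $H^\bullet(\Gamma',\mathcal B)$ with $H^\bullet(\Delta,A)$. The map $B_0$ becomes restriction to $\Delta \cap \xi\Delta\xi^{-1}$, followed by corestriction to $\xi\Delta\xi^{-1}$ and conjugation by $\xi$. This is $U$.

Use the resolution $F_1 \to F_0$ of $\Z$ in which $F_0 = \Z[\Gamma']$ and $F_1$ is the augmentation ideal, free of rank $r-1$. Then
\[
C^\bullet := \mathrm{Hom}_{\Gamma'}(F_\bullet,\mathcal A) = \mathrm{Hom}_\Delta(F_\bullet,A) \qquad \text{and} \qquad \mathrm{Hom}_{\Gamma'}(F_\bullet,\mathcal B) = \mathrm{Hom}_\Delta(F'_\bullet,A),
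\]
where $F'_\bullet$ is $F_\bullet$ with $\Delta$ acting through $\xi\Delta\xi^{-1}$. The map from the first complex to the second is $B$. Both $F_0$ and $F_0'$ are permutation modules on free $\Delta$-sets with $p+1$ orbits. An isomorphism of these sets respects the augmentations, and so gives an isomorphism $F_\bullet \cong F'_\bullet$. This yields $G$. Different choices of coset representatives change the coordinates on $\mathcal A_a$ and $\mathcal B_a$ only by elements of $\Gamma_0(p)$, so $G$ has the stated form.
\end{proof}

We write $U = G \circ B$ on $C$ as well, and set
\[
\det(1 - ZU \mid C_\kappa) = \sum_{n \geq 0} P_n(\kappa) Z^n.
\]
An invariant function in $A_\kappa$ is periodic, hence constant. Therefore $H^0(\Delta,A_\kappa) = 0$ for $\kappa \neq 0$. For $\kappa = 0$ it has dimension at most one, and $U$ acts on it by $p$.

\section{$p$-adic estimates for minors}\label{S: estimates}

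Fix an integer $i \geq 1$, which we call a \emph{degree cut}. We will estimate $P_n(\kappa)$ relative to the index $n = ti$. Define
\begin{align*}
R_i &:= \{ m \in \Z \mid m \equiv \beta+1 \ (\mathrm{mod}\ p-1),\ \ (1 + 1/p)i < m < (p+1)i \}, \\
\tau(m) &:= \min\{ (p+1)i - m,\ pm - (p+1)i \}, \\
\lambda &:= t \sum_{0 \leq l < i} (l - \lfloor l/p \rfloor).
\end{align*}
The function $\tau$ has its maximum at $m = 2i$. With the convention $\mathrm{sgn}(0) = 1$, define
\[
g_i(\kappa) := p^{\lambda} \prod_{m \in R_i} (\kappa+1-m)^{r\tau(m)}, \qquad
s_i(\kappa) := p^{\,i - \lfloor i/p \rfloor} \prod_{m \in R_i} (\kappa+1-m)^{\mathrm{sgn}(m-2i)}.
\]

We write matrices with respect to the vectors $z^{(l)} := z^l/l!$ in each of the $t$ copies of $A$. This rescaling does not affect principal minors. Rows and columns are indexed by pairs $(x,l)$ with $1 \leq x \leq t$ and $l \geq 0$, and $l$ is the \emph{degree} of the index. Let $I_0$ be the set of indices of degree less than $i$. For a set $I$ of $ti+b$ indices put
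\[
D(I) := \sum_{(x,l) \in I \triangle I_0} |l-i|.
\]
Then
\begin{equation}\label{E: D}
\sum_I l = \sum_{I_0} l + bi + D(I) \qquad \text{and} \qquad D(I) \geq \frac{b^2}{2t} - \frac{|b|}{2}.
\end{equation}
In the next two lemmas, $I$ and $J$ are sets of $ti+b$ indices, and $B_{I,J}$ is the submatrix with rows $I$ and columns $J$. Its determinant lies in $\Q_p\langle \kappa \rangle$.

\begin{lemma}\label{L: Gauss}
The Gauss valuation of $\det B_{I,J}$ is at least
\[
\lambda + b\Big(1 - \frac1p\Big) i + D(I) - \frac{D(J)}{p-1} - O(1).
\]
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the ring of series $\sum \alpha_l (pz)^l/l!$ with $\alpha_l \in \Z_p\langle\kappa\rangle$. Suppose $\gamma \in \Sigma$ has first column divisible by $p$. Then $\chi(\gamma_3 z + \gamma_4) \in \mathcal R$. Also $\gamma z = z_0 + u$, where $z_0 \in \Z_p$ and $u \in pz\,\Z_p[[pz]]$, so that $u^n/n! \in \mathcal R$. We have
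\[
\sum_h \binom{\gamma z}{h} Y^h = (1+Y)^{z_0} \sum_n \frac{u^n}{n!} \log(1+Y)^n.
\]
The coefficient of $Y^h$ in any power of $\log(1+Y)$ has valuation at least $-\lfloor h/p \rfloor$, because $v(n) \leq n/p$ for all $n \geq 1$. Hence the coefficient of $z^{(l)}$ in $\binom zh \big| \gamma$ has valuation at least $l - \lfloor h/p \rfloor$.

Next, $\exp(Yz) = \sum_h (\exp Y - 1)^h \binom zh$. This shows that the coefficient of $\binom zh$ in $z^{(l)}$ has valuation at least $-(l-h)/(p-1)$. By the Cauchy--Binet formula, the valuation of the minor is at least
\[
\sum_I l - \frac{1}{p-1} \sum_J l + \min_{|J'| = ti+b} \sum_{(x,h) \in J'} \rho(h), \qquad \text{where} \quad \rho(h) := \frac{h}{p-1} - \Big\lfloor \frac hp \Big\rfloor.
\]
Now $0 \leq \rho(h) - \frac{h}{p(p-1)} < 1$. So $\rho(h) \geq \frac{i}{p(p-1)}$ for $h \geq i$, and the reverse inequality holds for $h \leq i - p(p-1)$. The minimum is therefore at least $\sum_{I_0} \rho + \frac{bi}{p(p-1)} - O(1)$. The lemma follows from (\ref{E: D}).
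\end{proof}

For an integer $j$ and a real number $u$, let $n_j(u)$ count the elements of $I \triangle I_0$, together with those of $J \triangle I_0$, whose degree satisfies $|l-i| \geq u$ and $\mathrm{sgn}(l-i) = \mathrm{sgn}(j)$.

\begin{lemma}\label{L: corank}
Let $m \in R_i$ and $j := m - 2i$. Then $\det B_{I,J}$ vanishes at $\kappa = m-1$ to order at least
\[
r\tau(m) + b\,\mathrm{sgn}(j) - n_j(|j|) - n_j\big( (|j|-1)/2 \big).
\]
\end{lemma}

\begin{proof}
Set $k := m-1$, so $k \geq i$. Here $\psi$ is trivial, and every integer matrix acts on $V_k = Sym^k$. For $f \in V_k^{p+1}$ we may write
\[
(B_0 f)_a = \Big( \sum_{a'} f_{a'}|\sigma_{a'} \Big) \Big| \sigma_a^{-1} w \ -\ f_a | w.
\]
The first term factors through $V_k$, which has dimension $m$. The second sends $z^l$ to a multiple of $z^{k-l}$ in the same copy of $A$. Let $W$ be the number of $(x,l) \in J$ with $l \leq k$ and $(x,k-l) \notin I$. These $W$ columns of $B_{I,J}$ span a space of dimension at most $rm$. So the corank at $\kappa = k$, and hence the order of vanishing, is at least $W - rm$.

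Write the indicator functions of $I$ and $J$ as $1_{I_0} + \alpha$ and $1_{I_0} + \alpha'$, and extend $\alpha$ by zero to negative degrees. Both $\alpha$ and $\alpha'$ have total sum $b$. They are nonnegative in degrees $\geq i$ and nonpositive in degrees $< i$. Then
\begin{align*}
W &= \sum_{(x,l)} \big( 1_{l<i} + \alpha'(x,l) \big) \big( 1_{k-l \geq i} - \alpha(x,k-l) \big) \\
&= t \min\{i, m-i\} + \sum_{l < i+j} \alpha' - \sum_{i+j \leq l \leq k} \alpha - \sum_{(x,l)} \alpha'(x,l)\,\alpha(x,k-l).
\end{align*}
The first term equals $rm + r\tau(m)$. The two middle terms together are at least $b - n_j(j)$ if $j \geq 0$, and at least $-b - n_j(|j|)$ if $j < 0$. A product in the last sum is positive only if $l-i$ and $k-l-i$ have the same sign. Their sum is $j-1$, so that sign is $\mathrm{sgn}(j)$, and one of them has absolute value at least $(|j|-1)/2$. Each index occurs in only one product, so the last sum is at most $n_j((|j|-1)/2)$.
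\end{proof}

\begin{theorem}\label{T: estimate}
Let $y \geq 1$ be an integer, and let $\cD_i$ be the affinoid of those $\kappa$ in the closed unit disc with
\[
v(\kappa+1-m) \leq y + |m-2i|/32 \qquad \text{for all } m \in R_i.
\]
Set $Q_b := P_{ti+b}/(g_i s_i^b)$. Then $v(Q_b(\kappa)) \geq cb^2 - O(y^2)$ for all $\kappa \in \cD_i$ and all $b \geq -ti$.
\end{theorem}

\begin{proof}
We have $P_{ti+b} = \pm \sum_{I,J} \det G_{J,I} \det B_{I,J}$, and we bound each term.

First consider $G$. Diagonal matrices in $SL_2(\Z_p)$ act on each $z^{(l)}$ by a unit. For $u \in \Z_p$,
\begin{align*}
z^{(l)} \big| \left(\begin{smallmatrix} 1 & u \\ 0 & 1 \end{smallmatrix}\right) &= \sum_{n \leq l} \frac{u^n}{n!}\, z^{(l-n)}, \\
z^{(l)} \big| \left(\begin{smallmatrix} 1 & 0 \\ pu & 1 \end{smallmatrix}\right) &= \sum_{n \geq 0} n! \binom{\kappa-l}{n} \binom{l+n}{n} (pu)^n z^{(l+n)}.
\end{align*}
Every element of $\Gamma_0(p)$ is a product of matrices of these three kinds. Since $\frac1{p-1} \leq \frac58 \leq 1$, an entry of $G$ with row degree $l$ and column degree $l'$ has valuation at least $\frac58(l-l')$. Thus $v(\det G_{J,I}) \geq \frac58 (D(J) - D(I))$.

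Dividing $\det B_{I,J}$ by a factor $\kappa+1-m$ does not change its Gauss valuation. Combining the two lemmas, and using $\frac{1}{p-1} \leq \frac14$, gives
\begin{equation}\label{E: term}
v\Big( \frac{\det G_{J,I} \det B_{I,J}}{g_i s_i^b} \Big) \geq \frac38 \big( D(I) + D(J) \big) - E - |b| - O(1),
\end{equation}
where
\[
E := \sum_{m = 2i+j \in R_i} \Big( n_j(|j|) + n_j\big( (|j|-1)/2 \big) \Big)\, v(\kappa+1-m).
\]

Consider those $m \in R_i$ with $|j| \leq h$ and with $j$ of one fixed sign. Let $m_0$ maximize $v(\kappa+1-m)$ among them. For the others we have $v(\kappa+1-m) \leq v(m-m_0)$. They lie in a progression of difference $p-1$, so by Legendre's formula their valuations sum to at most $h/(p-1)^2 \leq h/16$. Including $m_0$, the sum is at most $y + 3h/32$.

An index with $|l-i| = u$ enters $E$ through two such sums, with $h = u$ and $h = 2u+1$. It thus contributes at most $2y + 1 + 9u/32$ to $E$. It contributes $12u/32$ to the first term on the right of (\ref{E: term}). At most $4t$ indices have a given value of $u$, so
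\[
\frac38 \big( D(I)+D(J) \big) - E \geq \frac{D(I)+D(J)}{32} + \sum \Big( \frac u{16} - 2y - 1 \Big) \geq \frac{D(I)+D(J)}{32} - O(y^2).
\]
The result now follows from (\ref{E: D}).
\end{proof}

At the weight $\kappa = i-1$ there is a bound in the other direction. Its proof is a computation, which we postpone to Section \ref{SS: centre}.

\begin{lemma}\label{L: centre}
Let $V := V_{i-1}^t$, a subcomplex of $C_{i-1}$ of dimension $ti$. The slopes of $U$ are at most $i$ on $V$ and at least $i$ on $C_{i-1}/V$. Furthermore,
\[
v(\det(U \mid V)) = v(g_i(i-1)) + O(1).
\]
\end{lemma}

\section{Variation in $\kappa$}\label{S: variation}

We now move away from the weight $i-1$. The following lemma controls functions on a disc with holes.

\begin{lemma}\label{L: Lipschitz}
Let $\cD$ be the affinoid defined by $v(\kappa - \kappa_0) \geq h_0$ and finitely many conditions $v(\kappa - a_n) \leq \rho_n$. Let $F$ be analytic on $\cD$ with $|F| \leq 1$, and let $h \geq h_0$. Suppose $\kappa, \kappa' \in \cD$ are such that $v(\kappa - a_n)$ and $v(\kappa' - a_n)$ are at most $(\rho_n + h)/2$ for every $n$. Then
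\[
v(F(\kappa) - F(\kappa')) \geq v(\kappa - \kappa') - h.
\]
\end{lemma}

\begin{proof}
Discard any redundant conditions. By the Mittag-Leffler decomposition \cite[Section 2.2]{FvdP}, $F$ is a sum of power series with integral coefficients, each in one of the functions $(\kappa-\kappa_0)/p^{h_0}$ or $p^{\rho_n}/(\kappa - a_n)$. These functions are bounded by $1$ on $\cD$, and each satisfies the stated inequality.
\end{proof}

\subsection{Vertices of the Newton polygon}

Let $e$ be a large integer and set $y := \lceil \log_p(512e) \rceil$. Define
\[
\cU_i := \{ \kappa \mid v(\kappa+1-i) \geq e, \ \ v(\kappa+1-m) \leq y + |m-2i|/64 \text{ for all } m \in R_i \}.
\]

\begin{theorem}\label{T: vertex}
Suppose $e$ is large enough in terms of $p$ and $N$, and suppose $i-1 \in \cU_i$. Then there are an integer $b_0 = O(y)$ and a rational number $x \in [0,1]$ such that the following hold, with $\theta_i(\kappa) := v(s_i(\kappa)) + x$.
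\begin{enumerate}
\item For every $\kappa \in \cU_i$, the part of $C_\kappa$ of slope less than $\theta_i(\kappa)$ has dimension $ti + b_0$. These spaces are the fibres of a finite projective direct summand $C^{[i]}$ of the complex $C_{\cU_i}$.
\item For every $\kappa \in \cU_i$, the part $H^{[i]}_\kappa$ of $H_\kappa$ of slope less than $\theta_i(\kappa)$ has dimension $di + O(y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
At $\kappa = i-1$ the Fredholm determinant is the product of $\det(1 - ZU \mid V)$ and a series with constant term $1$. On any circle, its Gauss norm is therefore at least that of $\det(U \mid V) Z^{ti}$. By Lemma \ref{L: centre} there is a constant $K_0 = K_0(p,N)$ such that
\[
\min_b \big( v(Q_b(i-1)) - bx \big) \leq K_0 \qquad \text{for every real } x.
\]
Choose a rational $x \in [0,1]$ for which the minimum is attained at a single $b_0$. Theorem \ref{T: estimate} gives $b_0 = O(y)$.

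Apply Lemma \ref{L: Lipschitz} on $\cD_i$, with $h_0 = 0$ and $h = y$. For $\kappa \in \cU_i$ and every $b$,
\[
v\big( Q_b(\kappa) - Q_b(i-1) \big) - bx \geq e - y + cb^2 - O(y^2) - |b|.
\]
Since $y = O(\log e)$, the right side exceeds $K_0 + 1$ once $e$ is large. Hence $b_0$ is the unique minimizer at every $\kappa \in \cU_i$. This gives the dimension in (1).

The function $p^x s_i$ is a unit on $\cU_i$. After rescaling $Z$ by it, the Fredholm determinant has an invertible coefficient in degree $ti+b_0$ which strictly dominates all the others. Weierstrass preparation factors it over $\cO(\cU_i)$ into a polynomial of that degree and a coprime entire series. Riesz theory \cite[Theorem 3.3]{Bu} then gives $C^{[i]}$. The projector onto $C^{[i]}$ is a limit of polynomials in $U$, so it commutes with the differential.

The module $H^1(C^{[i]})$ commutes with specialization, being a cokernel. By our description of $H^0$, its fibres have constant dimension, except perhaps for an increase by one at $\kappa = 0$. Since $\cU_i$ is connected, the same is true of the direct summand coming from $\Gamma$. So it suffices to prove (2) at $\kappa = i-1$. By Lemma \ref{L: centre}, one of $V$ and $C^{[i]}_{i-1}$ contains the other, with codimension $|b_0|$. The natural map $H^1(\Delta,V_{i-1}) \to H^1(C^{[i]}_{i-1})$ therefore has kernel and cokernel of dimension $O(y)$. So does its direct summand $H^1(\Gamma,V_{i-1}) \to H^{[i]}_{i-1}$, and the source has dimension $di + O(1)$.
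\end{proof}

From now on $e$ is fixed, large enough for Theorem \ref{T: vertex} and for the arguments below. Thus $e$ and $y$ are $O(1)$. Only finitely many slopes on $C_0$ are at most $1$. We may therefore fix $i_0 = O(1)$ such that $\theta_i(0) > 1$ whenever $i \geq i_0$ and $\cU_i$ contains both $0$ and $i-1$.

\subsection{Matching eigensystems}

Call a cut $i \geq i_0$ \emph{good} for an integer $k$ if $i \equiv k+1 \pmod{p^e}$ and
\[
\max\{ v(i-m),\ v(k+1-m) \} \leq y + |m-2i|/128 \qquad \text{for all } m \in R_i.
\]
In that case $i-1$ and $k$ both lie in $\cU_i$. We will work under the following hypothesis, in which $X \geq 2$:
\begin{equation}\label{E: hypothesis}
\begin{gathered}
k, k' \in \Z, \qquad |k|, |k'| \leq X^2, \qquad k \equiv k' \pmod{p^e}, \\
\cJ \subset [i_0,X] \text{ is an interval with } k+1, k'+1 \notin R_i \text{ for all } i \in \cJ.
\end{gathered}
\end{equation}
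The condition $k+1 \notin R_i$ holds if $k \not\equiv \beta \pmod{p-1}$, if $i \geq k+1$, or if $i \leq (k+1)/(p+1)$.

\begin{lemma}\label{L: good levels}
There is a constant $L_0 = L_0(p,N)$ with the following property. Under (\ref{E: hypothesis}), there is a class $\cP$ modulo $(p-1)p^e$ such that, for every $L \geq L_0$, only
\[
O(Xp^{-cL} + L\log^2 X)
\]
terms of $\cP \cap \cJ$ lie in a run of $L$ consecutive terms none of which is good for both $k$ and $k'$.
\end{lemma}

This lemma is elementary, and is proved in Section \ref{SS: good}. We can now compare the eigensystems in two weights.

\begin{theorem}\label{T: matching}
There is a constant $K_1 = K_1(p,N) \geq e$ with the following property. Assume (\ref{E: hypothesis}), let $L \geq L_0$, and suppose $v(k-k') \geq K_1 \nu L$. Then there is an injective map $\pi$, defined on all but $O(Xp^{-cL} + L\log^2 X)$ of the integers in the interval $d\cJ$, such that
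\[
\pi(n) = n + O(L) \qquad \text{and} \qquad \phi_{\pi(n)}(\beta,k') \equiv \phi_n(\beta,k) \pmod{p^\nu}.
\]
This holds for every ordering of the ties.
\end{theorem}

\begin{proof}
Among the cuts in $\cP \cap \cJ$ which are good for both weights, let $i < i'$ be neighbours. Suppose they are at most $L$ steps apart in $\cP$. Since $i' - i \geq p^e$ and $b_0 = O(y)$, we have $C^{[i]} \subset C^{[i']}$ over $\cU := \cU_i \cap \cU_{i'}$. By the choice of $i_0$, the differential of $C^{[i']}/C^{[i]}$ is injective on every fibre. Its cokernel is therefore projective. Taking the summand coming from $\Gamma$, we obtain a projective $\cO(\cU)$-module $M$ with an action of $\T$, whose fibres are $H^{[i']}_\kappa / H^{[i]}_\kappa$. Its rank $n_1$ is $O(L)$.

The residue field of $\cO$ is infinite. We may therefore choose $T \in \T \otimes \cO$ such that
\[
v(\phi(T) - \phi'(T)) = \min_{T' \in \T} v(\phi(T') - \phi'(T'))
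\]
for every eigensystem $\phi$ of $M_k$ and every eigensystem $\phi'$ of $M_{k'}$. The coefficients of the characteristic polynomial of $T$ on $M$ are analytic on $\cU$ and bounded by $1$. Lemma \ref{L: Lipschitz} applies to $k$ and $k'$ with $h_0 = h = e$. It shows that the two specializations of this polynomial are congruent modulo $p^{v(k-k')-e}$.

On a closed disc of radius $p^{-\nu}$, a monic polynomial of degree $n_1$ has Gauss norm at least $p^{-\nu n_1}$. For $K_1$ large we have $v(k-k') - e > \nu n_1$. The two specializations then have the same number of roots in every such disc in $\cO$. By the choice of $T$, the eigensystems of $M_k$ and $M_{k'}$ may be matched bijectively modulo $p^\nu$.

In either list, these eigensystems occupy the positions from $di + O(1)$ to $di' + O(1)$. By Lemma \ref{L: good levels}, such blocks cover $d\cJ$ with the stated number of exceptions.
\end{proof}

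For $S \subset \cE_\nu$, define
\[
N_S(\beta,k,X) := \#\{ n \leq dX \mid \phi_n(\beta,k) \bmod p^\nu \in S \}.
\]
Taking $L = \lfloor \log_p X/(2K_1\nu) \rfloor$ in the theorem gives:

\begin{corollary}\label{C: counting}
Assume (\ref{E: hypothesis}) with $\cJ = [i_1,X]$, and suppose $v(k-k') \geq \frac12 \log_p X$. Then, uniformly in $S$ and in the ordering of ties,
\[
N_S(\beta,k,X) = N_S(\beta,k',X) + O_\nu(X^{1-c/\nu} + i_1).
\]
\end{corollary}

\section{Equidistribution and congruences}

We first construct a limit measure for every $\kappa \in \Z_p$. For real $X \geq 1$, choose an integer $k(X) \geq 0$ with
\[
k(X) \equiv \beta+1 \pmod{p-1}, \qquad v(k(X) - \kappa) \geq \tfrac12 \log_p X, \qquad k(X) = X + O(\sqrt X).
\]
Set $F(X) := N_S(\beta,k(X),X)$. Write $\eta := c/\nu$, which we may suppose is at most $1/2$.

\begin{theorem}\label{T: measure}
There is a countably supported probability measure $\mu_{\beta,\kappa,\nu}$ on $\cE_\nu$ such that
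\[
F(X) = \mu_{\beta,\kappa,\nu}(S)\, dX + O_\nu(X^{1-\eta}),
\]
uniformly in $S$ and $\kappa$. Furthermore, $\|\mu_{\beta,\kappa,\nu} - \mu_{\beta,\kappa',\nu}\| \ll p^{-c\,v(\kappa-\kappa')/\nu}$.
\end{theorem}

\begin{proof}
For each weight $k(X)$, Lemma \ref{L: reflection} applies with $\psi = \omega^{-1}$ and $\beta^* = \beta+2$. These weights are congruent to neither $\beta$ nor $\beta^*$, so Corollary \ref{C: counting} applies to them on both components with $i_1 = i_0$. Let $S^*$ be the twist of $S$ by $\psi^{-1}$. For $X = X_1 + X_2$, Lemma \ref{L: reflection} gives
\begin{align*}
F(X) &= N_{S^*}(\beta^*,k(X),X) + O_\nu(X^{1-\eta}), \\
F(X) &= N_S(\beta,k(X),X_1) + N_{S^*}(\beta^*,k(X),X_2) + O_\nu(X^{1-\eta}).
\end{align*}
Suppose $X_1, X_2 \geq X^{2/3}$. In the second line, the corollary lets us replace $k(X)$ by $k(X_1)$ in the first term and by $k(X_2)$ in the second. It also shows that the ordering of ties is immaterial. Using the first line at $X_2$, we obtain
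\begin{equation}\label{E: Cauchy}
F(X_1+X_2) = F(X_1) + F(X_2) + O_\nu\big( (X_1+X_2)^{1-\eta} \big).
\end{equation}

The case $X_1 = X_2$ shows that $F_\infty(X) := \lim_n 2^{-n} F(2^n X)$ exists and equals $F(X) + O_\nu(X^{1-\eta})$. Applying (\ref{E: Cauchy}) to $2^n X_1$ and $2^n X_2$ shows that $F_\infty$ is additive on the positive reals. It is nonnegative, and hence linear. Define $\mu_{\beta,\kappa,\nu}(S) := F_\infty(X)/(dX)$. All errors are uniform in $S$. Thus $\mu_{\beta,\kappa,\nu}$ is a limit in norm of finitely supported probability measures, and so is a countably supported probability measure.

For the last statement, apply Theorem \ref{T: matching} to the weights $k(X)$ chosen for $\kappa$ and for $\kappa'$. Take $L = \lfloor v(\kappa-\kappa')/(K_1\nu) \rfloor$ and let $X \to \infty$. If $L < L_0$ the bound is trivial.
\end{proof}

For an even integer $k$, let $\beta$ be its class modulo $p-1$, take $\kappa = k$, and define $\mu_{k,\nu} := \mu_{\beta,k,\nu}$.

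\begin{proof}[Proof of Theorem \ref{T: fixed weight}]
Apply Corollary \ref{C: counting} to $k$ and $k(X)$, with $i_1 = \max\{i_0, k+1\}$. With Theorem \ref{T: measure} this gives
\[
N_S(\beta,k,X) = \mu_{k,\nu}(S)\,dX + O_{k,\nu}(X^{1-\eta}).
\]
Take $dX = 2n$ and use Lemma \ref{L: comparison}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: weight aspect}]
Set $X := (k+1)/(p+1)$, so that $dX = 2\dim S_{k+2}(\Gamma_0(N)) + O(1)$. For $k$ large, (\ref{E: hypothesis}) holds for $k$ and $k(X)$ with $\cJ = [i_0,X]$. Hence
\[
N_S(\beta,k,X) = \mu_{k,\nu}(S)\,dX + O_\nu(X^{1-\eta}).
\]

It remains to identify the eigensystems being counted. By Lemma \ref{L: good levels} there is a cut $i \leq X$, good for $k$, with $i = X - O_\nu(X^{1-\eta})$. The space $H^{[i]}_k$ has dimension at most $dX + O(1)$. The $p$-new forms contribute $(p-1)dX + O(1)$ terms of slope $k/2$ to $\Phi(\beta,k)$. They cannot all lie in $H^{[i]}_k$, so every slope in $H^{[i]}_k$ is less than $k/2$.

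Apart from $O(1)$ Eisenstein terms, $H^{[i]}_k$ therefore comes from $p$-stabilizations of cusp forms of level $N$, each occurring twice. The two stabilizations of a form have slopes with sum $k+1$, so at most one of them appears. Since $\dim H_k^{[i]} = dX - O_\nu(X^{1-\eta})$, all but $O_\nu(X^{1-\eta})$ of the forms of level $N$ do appear. This proves the first statement. The second is contained in Theorem \ref{T: measure}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: Kummer}]
Let $L$ be large in terms of $\varepsilon$, and let $K \geq K_1 L$ be a large multiple of $L$. We may write $2\Pi = dh$, where $h$ is a multiple of $(p-1)p^{K\nu}$. For large $X$, choose $k_1 \in [X,2X]$ with
\[
k_1 \equiv \beta+1 \pmod{p-1} \qquad \text{and} \qquad k_1 \equiv k \pmod{p^{K\nu}},
\]
and set $k_2 := k_1 + h$. Follow a position $n \leq dX$ through the lists
\[
\Phi(\beta,k) \to \Phi(\beta,k_1) \to \Phi(\beta+2,k_1) \to \Phi(\beta+2,k_2) \to \Phi(\beta,k_2) \to \Phi(\beta,k).
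\]
The first, third and fifth arrows are the injections of Theorem \ref{T: matching}, with $3X$ in place of $X$. They preserve eigensystems modulo $p^\nu$ and move positions by $O(L)$. The second and fourth are the reflections of Lemma \ref{L: reflection}. They send $n$ to $d(k_1+1) - n + O(1)$ and to $d(k_2+1) - n + O(1)$ respectively, and their twists cancel.

The composite is defined outside a set of $O(Xp^{-cL}) + o(X)$ positions. It sends $n$ to $n + dh + O(L)$ and preserves the eigensystem modulo $p^\nu$. By Lemma \ref{L: comparison}, halving the positions gives the theorem.
\end{proof}

\section{Postponed proofs}

\subsection{Proof of Lemma \ref{L: comparison}}\label{SS: comparison}

Let $T \in 1 + p(\T \otimes \Z_p)$. Taking determinants on finite slope parts, set
\[
D_T(\kappa,Z) := \frac{\det(1 - ZUT \mid H^1(\Gamma,A_\kappa))}{\det(1 - ZUT \mid H^0(\Gamma,A_\kappa))}.
\]
Extend $T$ by zero on the complement of $H^\bullet(\Gamma,A)$ in $H^\bullet(\Delta,A)$. It is induced by a chain map $\widetilde T$, given by a matrix over $\Q_p[\Sigma]$ independent of $\kappa$. Then $D_T$ is the quotient of the Fredholm determinants of $U\widetilde T$ on $C^1$ and on $C^0$. Its coefficients are therefore continuous in $\kappa$.

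Let $k_n := k + (p-1)p^n$ with $n$ large, and write $M^\dagger$ for the full space of overconvergent forms. By \cite{Co1}, forms of weight $k_n+2$ and slope less than $k_n+1$ are classical. With the Eichler--Shimura isomorphism this gives
\[
D_T(k_n,Z) \equiv \det(1 - ZUT \mid M^\dagger_{k_n+2} \oplus S^\dagger_{k_n+2}) \pmod{p^{k_n+1}}.
\]
The right side is also continuous in the weight \cite{Co2}. Letting $n \to \infty$, we get an equality at $k$.

Now compare the reciprocal roots of a given slope. They are the numbers $\alpha\phi(T)$, where $\alpha$ is the eigenvalue of $U$ attached to the eigensystem $\phi$. The two multisets agree for every $T$, so the multisets of linear forms $\alpha\phi$ agree. Evaluating at $1$ recovers $\alpha$. Since $H^0$ and $M^\dagger_{k+2}/S^\dagger_{k+2}$ are finite dimensional, the lemma follows. \qed

\subsection{Proof of Lemma \ref{L: centre}}\label{SS: centre}

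Set $k := i-1$ and write $\psi = \omega^q$ with $1 \leq q \leq p-1$. The bound on $C_k/V$ follows from the norm estimate on $A_k/V_k$ in Section \ref{S: cohomology}.

On $V_k^{p+1}$, the operator $B_0$ is a composite of three maps. The first applies $\sigma_{a'}$ to the $a'$-th copy of $Sym^k$. The second is the scalar matrix
\[
M_\psi := \big( \psi(\det(u_{a'},u_a)) \big)_{a,a'}, \qquad \psi(0) := 0.
\]
The third applies $\sigma_a^{-1}w$ to the $a$-th copy.

We claim that $pM_\psi^{-1}$ is integral and $v(\det M_\psi) = p-q$. If $q = p-1$, then $M_\psi$ is the all-ones matrix minus the identity, and the claim is clear. If $q < p-1$, orthogonality of characters gives $M_\psi M_{\psi^{-1}}^{\mathrm t} = p$. The elementary divisors of $M_\psi$ are then $1$ or $p$. Modulo $p$ the matrix is $(\det(u_{a'},u_a)^q)$, which has rank $q+1$ by the binomial theorem and Vandermonde's determinant. This proves the claim.

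The elementary divisors of $w$ on $Sym^k$ are $1, p, \ldots, p^k$, and $G$ is an automorphism of the lattice of integral polynomials. Hence $p^i U^{-1}$ preserves this lattice, so the slopes on $V$ are at most $i$. Also,
\begin{equation}\label{E: det}
v(\det(U \mid V)) = r \Big( (p+1)\frac{i(i-1)}2 + (p-q)i \Big).
\end{equation}

We now compute $v(g_i(i-1))$. Write $x_+ := \max\{x,0\}$ and set $h(x) := (pi-x)_+ - (i-x)_+$. For $x > 0$ we have $\tau(i+x)_+ = h(x) - h(px)$. The condition $i + x \equiv \beta+1 \pmod{p-1}$ says that $x \equiv q$, and this class is stable under multiplication by $p$. Summing over positive $x \equiv q \pmod{p-1}$,
\[
\sum_{m \in R_i} \tau(m)\big( 1 + v(m-i) \big) = \sum_x \sum_{n \geq 0} \big( h(p^n x) - h(p^{n+1}x) \big) = \sum_x h(x).
\]
Since $(i-x)_+ = (pi - x - (p-1)i)_+$, the last sum also telescopes. It equals
\[
\sum_{n=0}^{i-1} \big( pi - q - (p-1)n \big) = (p+1)\frac{i(i-1)}2 + (p-q)i.
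\]
Comparing with (\ref{E: det}) gives
\[
v(g_i(i-1)) - v(\det(U \mid V)) = \lambda - r\sum_{m \in R_i} \tau(m).
\]
Both terms on the right equal $r(p^2-1)i^2/(2p) + O(1)$. For $\lambda$, this holds because $l - \lfloor l/p \rfloor - (1-\frac1p)(l+\frac12)$ is periodic with mean zero. For the sum, it holds because the trapezoidal rule for $\tau_+$ is exact away from its three corners. \qed

\subsection{Proof of Lemma \ref{L: good levels}}\label{SS: good}

At most one integer $j$ satisfies
\begin{equation}\label{E: resonance}
\min\{ e, v(k+1+j) \} > y + |j|/256.
\end{equation}
Indeed, two such integers would be congruent modulo $p^y \geq 512e$, and both would be less than $256e$ in absolute value. If there is one, call it $j_0$. Since $p \geq 5$, the number $2i$ takes at least two values modulo $p-1$. We may thus choose the class $\cP$ so that
\[
i \equiv k+1 \pmod{p^e} \qquad \text{and} \qquad 2i + j_0 \not\equiv \beta+1 \pmod{p-1} \qquad \text{for } i \in \cP.
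\]

Let $\Lambda(i)$ stand for any of the three linear functions $-i$, $k+1-2i$ and $k'+1-2i$. On $\cP$, each is congruent to $-(k+1)$ modulo $p^e$. Call $i \in \cP \cap \cJ$ \emph{bad} if it is not good for both weights. For a bad $i$ there are $\Lambda$ and $m = 2i+j \in R_i$ with
\[
h := v(\Lambda(i) - j) > y + |j|/128.
\]
As $j \neq j_0$, the inequality (\ref{E: resonance}) fails, so $\min\{e,h\} \leq y + |j|/256$. This forces $e \leq y + |j|/256$, and hence $h > 2e - y \geq 3e/2$. By (\ref{E: hypothesis}) the integer $\Lambda(i) - j$ is nonzero, so $h = O(\log X)$.

Say that $i$ has \emph{depth} $h$ if some $\Lambda(i)$ is at distance less than $128h$ from a multiple of $p^h$. We have shown that every bad $i$ has a depth $h$ with $3e/2 < h \ll \log X$. Among any $L'$ consecutive terms of $\cP$, the number with depth $h$ is at most
\begin{equation}\label{E: depth count}
768h\,(L'p^{e-h} + 1).
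\end{equation}

Consider $L$ consecutive terms of $\cP$. Let $h_1 = O(\log L)$ be the least integer with $p^{h_1} > 4p^{e+1}L$. As $e$ is large, (\ref{E: depth count}) shows that at most $L/2 + O(\log^2 L)$ of these terms have a depth in $(3e/2, h_1]$. For depths in $(h_1, L/4000]$, each $\Lambda$ can involve only one multiple of $p^{h_1}$. These depths account for at most $3(256L/4000 + 1)$ terms. For $L \geq L_0$ the total is less than $L$. Hence every run of $L$ bad terms contains one with a depth $h$ satisfying $L/4000 < h \ll \log X$.

Apply (\ref{E: depth count}) to the whole of $\cP \cap \cJ$. The number of terms with such a depth is $O(Xp^{-L/5000} + \log^2 X)$. A maximal run of $L' \geq L$ bad terms contains at least $L'/(2L)$ of them. Multiplying the last bound by $2L$ proves the lemma. \qed

\begin{thebibliography}{99}

\bibitem{AL} A. O. L. Atkin and W. Li, \emph{Twists of newforms and pseudo-eigenvalues of $W$-operators}, Invent. Math. \textbf{48} (1978).

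\bibitem{BBL} C. Bao, J. Bergdall and B. Levin, \emph{On the distribution of modular points on deformation spaces}, arXiv:2612.50741.

\bibitem{BP1} J. Bergdall and R. Pollack, \emph{Arithmetic properties of Fredholm series for $p$-adic modular forms}, Proc. Lond. Math. Soc. \textbf{113} (2016).

\bibitem{BP2} J. Bergdall and R. Pollack, \emph{Slopes of modular forms and the ghost conjecture}, arXiv:1611.03804.

\bibitem{BdV} J. Bergstr\"om and S. de Vries, \emph{Periodicity of traces of Hecke operators modulo prime powers}, arXiv:2601.03029.

\bibitem{Bu} K. Buzzard, \emph{Eigenvarieties}, in $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. 320, 2007.

\bibitem{BG} K. Buzzard and T. Gee, \emph{Slopes of modular forms}, arXiv:1502.02518.

\bibitem{Cal} F. Calegari, \emph{Congruences between modular forms}, lecture notes, Arizona Winter School, 2013.

\bibitem{Co1} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. \textbf{124} (1996).

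\bibitem{Co2} R. Coleman, \emph{$p$-adic Banach spaces and families of modular forms}, Invent. Math. \textbf{127} (1997).

\bibitem{CDF} J. B. Conrey, W. Duke and D. W. Farmer, \emph{The distribution of the eigenvalues of Hecke operators}, Acta Arith. \textbf{78} (1997).

\bibitem{FvdP} J. Fresnel and M. van der Put, \emph{Rigid analytic geometry and its applications}, Birkh\"auser, 2004.

\bibitem{Ha} C. D. Haessig, \emph{$L$-functions of symmetric powers of Kloosterman sums (unit root $L$-functions and $p$-adic estimates)}, arXiv:1504.05802.

\bibitem{Hi} H. Hida, \emph{Iwasawa modules attached to congruences of cusp forms}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986).

\bibitem{Jo} N. Jochnowitz, \emph{A study of the local components of the Hecke algebra mod $l$}, Trans. Amer. Math. Soc. \textbf{270} (1982).

\bibitem{LTXZ} R. Liu, N. X. Truong, L. Xiao and B. Zhao, \emph{Slopes of modular forms and geometry of eigencurves}, arXiv:2302.07697.

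\bibitem{LWX} R. Liu, D. Wan and L. Xiao, \emph{The eigencurve over the boundary of weight space}, Duke Math. J. \textbf{166} (2017).

\bibitem{PS} R. Pollack and G. Stevens, \emph{Overconvergent modular symbols and $p$-adic $L$-functions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{44} (2011).

\bibitem{Se} J.-P. Serre, \emph{R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$}, J. Amer. Math. Soc. \textbf{10} (1997).

\bibitem{Wa} D. Wan, \emph{Dimension variation of classical and $p$-adic modular forms}, Invent. Math. \textbf{133} (1998).

\end{thebibliography}

\end{document}
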